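\documentclass{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\Alt}{\operatorname{Alt}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Sub}{\operatorname{Sub}}
\newcommand{\Max}{\operatorname{Max}}
\newcommand{\sm}{\smallsetminus}
\newcommand{\E}{\mathbb{E}}

\begin{document}

\begin{abstract}
Let $G$ be a countable simple locally finite group which is not finitary over a finite field. We show that the maximal subgroups containing a nontrivial ergodic invariant random subgroup of $G$ are point stabilizers of highly transitive actions, and that they form the union of a Poisson process and a sequence of independent points. We deduce a complete classification of the ergodic invariant random subgroups when $G$ is an inductive limit of direct products of finite simple groups under arbitrary embeddings.
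\end{abstract}

\title[Invariant random subgroups]{Invariant random subgroups of simple locally finite groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Introduction} \label{S:intro}

A countable group $G$ acts by conjugation on the compact space $\Sub_G$ of its subgroups, and an invariant Borel probability measure for this action is called an {\em invariant random subgroup\/} or IRS. By Ab\'ert-Glasner-Vir\'ag \cite{agv}, the IRS's are exactly the distributions of the point stabilizers in probability measure preserving actions of $G$. A simple group has the two trivial ergodic IRS's $\delta_1$ and $\delta_G$, and the problem is to find the others.

For simple locally finite groups, this problem has been studied one family at a time. Vershik \cite{v} dealt with finitary permutations (see also Thomas \cite{t}), and Atar-Levit \cite{al} have recently treated the finitary special linear groups over finite fields. Thomas and Tucker-Drob classified the ergodic IRS's first of the strictly diagonal limits of finite symmetric groups \cite{tt1}, and then of all inductive limits of finite alternating groups \cite{tt2}. Dudko-Medynets \cite{dm} handled the simple block-diagonal limits with finitely many ergodic measures, and Zheng \cite{z} obtained further classifications from a double commutator lemma for groups of homeomorphisms. In each case, the group comes equipped with natural actions, in terms of which the answer is stated. In this paper, we will start from an abstract simple locally finite group and will recover the natural actions from the IRS.

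We will call a group {\em finitary\/} if it has a faithful representation over a {\em finite\/} field in which $g-1$ has finite rank for every element $g$. By Hall \cite{h}, the infinite simple groups of this kind are the finitary alternating groups and the finitary analogues of the finite classical groups. We will consider all of the remaining countable simple locally finite groups $G$.

Let $X$ be the Borel space of maximal subgroups of $G$. For $g \in G$ and $H \leqslant G$, let
\[
X_g = \{\, M \in X \mid g \notin M \,\} \quad \text{and} \quad
\Max(H) = \{\, M \in X \mid H \leqslant M \,\}.
\]
A subset of $X$ is {\em locally finite\/} if it meets each $X_g$ in a finite set.

\begin{Def} \label{D:adm}
A $G$-invariant Borel measure $\Lambda$ on $X$ is {\em admissible\/} if $\Lambda(X_g) < \infty$ for all $g \in G$, and the measure of every invariant Borel set is either an integer or $\infty$.
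\end{Def}

Equivalently, $\Lambda$ is finite on each $X_g$ and $\Lambda = \mu + \sum_i \mu_i$, where $\mu$ is an invariant measure with no invariant sets of finite positive measure, and $(\mu_i)$ is a finite or infinite sequence of ergodic probability measures, possibly with repetitions. Let $P_\Lambda$ be the union of a Poisson process with intensity $\mu$ and a sequence of points with distributions $\mu_i$, all chosen independently. Let $\nu_\Lambda$ be the distribution of the subgroup $\bigcap P_\Lambda$. In particular, $\nu_0 = \delta_G$. Recall that an action is {\em highly transitive\/} if it is $k$-transitive for every $k$.

\begin{Thm} \label{T:main}
Let $G$ be a countable simple locally finite group which is not finitary.
\begin{enumerate}
\item[(i)] Let $\nu$ be an IRS with $\nu(\{1\}) = 0$. Then for $\nu$-a.e.\ $H$, the set $\Max(H)$ is locally finite; and for each $M \in \Max(H)$, the intersection of the other members of $\Max(H)$ acts highly transitively on $G/M$.
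\item[(ii)] If $\nu \neq \delta_1$ is an ergodic IRS, then there is a unique admissible measure $\Lambda$ such that $\Max(H)$ has the same distribution as $P_\Lambda$.
\item[(iii)] The map $\Lambda \mapsto \nu_\Lambda$ is a bijection from the admissible measures onto the ergodic IRS's other than $\delta_1$ which concentrate on intersections of maximal subgroups.
\end{enumerate}
\end{Thm}

Here an empty intersection is $G$. For example, in any probability measure preserving action of $G$, almost every nontrivial orbit on which $G$ is primitive is one on which $G$ is highly transitive. For a wide class of groups, we will show that every ergodic IRS other than $\delta_1$ is accounted for by (iii).

\begin{Thm} \label{T:semi}
Let $G$ be a simple group which is not finitary and which is the union of an increasing chain of finite groups $G_n$, each a direct product of nonabelian simple groups. Then the ergodic IRS's of $G$ are
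\[
\{\, \delta_1 \,\} \cup \{\, \nu_\Lambda \mid \Lambda \text{ is admissible} \,\}.
\]
Furthermore, every admissible measure concentrates on limits of point stabilizers $(G_n)_u$ for the natural actions of alternating direct factors of the $G_n$.
\end{Thm}

Nothing is assumed about the embeddings $G_n \hookrightarrow G_{n+1}$, or about the number and types of the simple factors. If there are no alternating factors, as for a union of finite simple groups of Lie type, then $\delta_1$ and $\delta_G$ are the only ergodic IRS's. If $G$ is a simple strictly diagonal limit, then the limits of natural point stabilizers are the stabilizers of points in a uniquely ergodic action on a Cantor set. So the admissible measures are the integer multiples of one probability measure, and we recover the list in \cite{tt1}.

For an arbitrary $G$, Theorem \ref{T:main} describes the intersection of the maximal subgroups containing $H$, but not the position of $H$ inside this intersection. Our last result shows that the latter problem includes the classification of the ergodic IRS's of every locally finite group.

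\begin{Thm} \label{T:wild}
For every countable locally finite group $K$, there exist a countable simple locally finite group $G$ which is not finitary and an injection from the ergodic IRS's of $K$ into the nontrivial ergodic IRS's of $G$, such that all of the resulting IRS's have the same admissible measure.
\end{Thm}

As in \cite{tt1,tt2}, we will study $H$ through the proportion of the conjugates of a fixed element which lie in $H \cap G_n$, and Lemma \ref{L:second} is a version of a second moment estimate from \cite{tt1}. One-parameter families of Poisson type already occur in \cite{tt2}. The use of ultraproducts to produce finitary representations is taken from Hall's work \cite{h}; the subgroups $E_A$ in Lemma \ref{L:core} are instances of Wielandt's single-headed subnormal subgroups \cite{w}; and the proof of Lemma \ref{L:alt} is related to the double commutator argument of \cite{z}. Our proofs depend on the classification of the finite simple groups.

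This paper is organized as follows. Section \ref{S:ultra} contains some preliminaries, and Section \ref{S:outline} outlines the argument. In Section \ref{S:finite}, we will prove the necessary lemmas on finite groups. In Sections \ref{S:frame} and \ref{S:max}, we will analyze a generic subgroup and its maximal overgroups. The three theorems will be proved in Sections \ref{S:proof}, \ref{S:semi} and \ref{S:wild}.

\section{Finitary actions and ultraproducts} \label{S:ultra}

Until the end of Section \ref{S:semi}, $G$ is a countable simple locally finite group which is not finitary. In particular, $G$ is infinite. We fix an increasing chain of finite subgroups $G_n$ with union $G$.

An element $g$ acts {\em finitarily\/} on a set if it moves only finitely many points, and on a vector space over a finite field if $g - 1$ has finite rank. By passing to the permutation module over $\mathbb{F}_2$, we can regard the first notion as a special case of the second.

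\begin{Lem} \label{L:nonfin}
Let $1 \neq g \in G$.
\begin{enumerate}
\item[(i)] If $G$ acts on a set, or on a vector space over a finite field, and $g$ acts finitarily, then the action is trivial.
\item[(ii)] If $1 < J < G$, then infinitely many conjugates of $J$ omit $g$.
\end{enumerate}
\end{Lem}

\begin{proof}
In (i), the elements which act finitarily form a normal subgroup, which must be $G$. Hence the action is not faithful, and so it is trivial. If (ii) fails, then $g$ acts finitarily on the conjugacy class of $J$, and so $J$ is normal.
\end{proof}

\begin{Lem} \label{L:width}
\begin{enumerate}
\item[(i)] If $x$, $x'$ are automorphisms of a vector space over $\mathbb{F}_q$ such that $x-1$ and $x'-1$ have rank at most $r$, then $|\langle x, x' \rangle| \leq |\mathrm{GL}_{4r}(q)|$.
\item[(ii)] If a permutation $x$ moves $s$ points, then there is a set $A$ with $|A| \geq s/3$ and $xA \cap A = \emptyset$. Also, $[x,y]$ has order at least $s/3 - 1$ for some $y \in \Alt(A)$.
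\end{enumerate}
\end{Lem}

\begin{proof}
For (i), let $C$ be the common fixed space and let $W$ be the sum of the images of $x-1$ and $x'-1$. A complement to $C \cap W$ in $C$ has codimension at most $4r$. It has a complement which contains $W$ and is therefore invariant. For (ii), take alternate points from each cycle of $x$, and let $y$ be a cycle of maximal odd length in $A$.
\end{proof}

Given a nonprincipal ultrafilter $\omega$ on $\mathbb{N}$, we regard $G$ as a subgroup of the ultraproduct $L = \prod_\omega G_n$. Ultraproducts of subgroups, of finite $G_n$-sets, of integers, and so on, are said to be {\em internal}. By \L o\'s's Theorem, results about finite groups can be applied to internal objects. The words ``finite'' and ``infinite'' always have their usual meanings, and a proportion is {\em negligible\/} if its limit along $\omega$ is $0$. For $K \leqslant G$, we let $K^* = \prod_\omega (K \cap G_n)$. Note that $K^* \cap G = K$.

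\section{An outline of the proof of Theorem \ref{T:main}} \label{S:outline}

Let $H$ be a generic subgroup and let $1 \neq g \in H$. We fix a chief series $(N_i)$ of each $G_n$ and pass to a suitable ultraproduct. A martingale argument shows that $H^*$ contains a non-negligible proportion of the $N_i$-conjugates of $g$, for all $i$ at once.

Consider a simple direct factor $T$ of a chief factor such that $G$ normalizes but does not centralize $T$. Either $H^*$ covers $T$, or else $T = \Alt(\Omega)$ and $H^*$ covers the pointwise stabilizer of a small set $U_T \subset \Omega$. We will show that in the alternating case, $H^*$ actually {\em contains\/} a canonical lift of this stabilizer. Hence every overgroup of $H$ has a well-defined ``support'' inside $U_T$.

If $M \in \Max(H)$, then the groups $M^*N_i \cap G$ drop from $G$ to $M$ in a single step. By examining this step, we will find a point $u$ in some $U_T$ such that $M = G_u$. The canonical lifts then provide enough elements to prove (i). Finally, (i) implies that the distribution of $\Max(H)$ is unchanged when its members are conjugated independently of each other, and this leads to (ii) and (iii).

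\section{Finite permutation groups} \label{S:finite}

We will use the following consequences of the character bounds of Gluck \cite{g} and Larsen-Shalev-Tiep \cite[Theorem 1.2.1]{lst}. The {\em support\/} of an element of a finite simple classical group is the least codimension of an eigenspace of a preimage, acting on the natural module over the algebraic closure.

\begin{Thm} \label{T:char}
For each $\varepsilon > 0$, there exists $b$ with the following property. Let $T$ be a finite simple group of Lie type over $\mathbb{F}_q$ and let $1 \neq x \in T$. If $q \geq b$, or if $T$ is classical and $x$ has support at least $b$, then $|\chi(x)| \leq \varepsilon \chi(1)$ for every nontrivial irreducible character $\chi$ of $T$.
\end{Thm}

\begin{Lem} \label{L:coset}
Let $D \leqslant T$ be finite groups, and suppose that a left coset of $D$ contains a proportion at least $\delta$ of the conjugacy class $x^T$. Then
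\[
\delta^2 \leq \frac{1}{[T:D]} + \max_{\chi \neq 1} \frac{|\chi(x)|^2}{\chi(1)^2},
\]
where $\chi$ ranges over the irreducible characters of $T$.
\end{Lem}

\begin{proof}
Let $\sum m_\chi \chi$ be the permutation character of $T/D$. If $x_1, x_2 \in x^T$ are independent and uniform, then the probability that $x_1^{-1}x_2 \in D$ is at least $\delta^2$. It is also equal to $[T:D]^{-1} \sum m_\chi |\chi(x)|^2/\chi(1)$. Now use that $m_1 = 1$ and $\sum m_\chi \chi(1) = [T:D]$.
\end{proof}

\begin{Lem} \label{L:alt}
For all $\delta, \eta > 0$, there exists $s$ with the following property. Let $D \leqslant T = \Alt(\Omega)$ and let $x \in T$ move at least $s$ points. If a left coset of $D$ contains a proportion at least $\delta$ of $x^T$, then $\Alt(\Omega \sm U) \leqslant D$ for some set $U$ with $|U| \leq \eta |\Omega|$.
\end{Lem}

\begin{proof}
Fix $k \geq 5$ such that $k > 2/\delta$ and $(\delta/4)^{1/(k-1)} \geq 1 - \eta$, and suppose that $s \gg k$. Choose $(\gamma, A)$ uniformly among the pairs such that $\gamma \in x^T$ and $A$ is a $k$-set disjoint from $B = \gamma^{-1}A$. Then $\gamma$ is uniform in $x^T$, and $(A,B)$ is a uniform pair of disjoint $k$-sets.

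Let $Y$ be the set of $y \in \Alt(A)$ such that $y\gamma y^{-1}$ lies in the given coset. Conjugating $\gamma$ by a random element of $\Alt(A)$ preserves the distribution of $(\gamma,A)$. Hence with probability at least $\delta/2$, the set $Y$ has density at least $\delta/2$. For $y_1, y_2 \in Y$, the group $D$ contains
\[
(y_1 \gamma y_1^{-1})^{-1} (y_2 \gamma y_2^{-1}) = y_1 y_2^{-1} \cdot \gamma^{-1} y_1^{-1} y_2 \gamma \in \Alt(A) \times \Alt(B).
\]
Since $\Alt(A)$ has no proper subgroup of index less than $k$, it follows that with probability at least $\delta/2$, the group $D \cap (\Alt(A) \times \Alt(B))$ projects onto $\Alt(A)$.

So for a proportion at least $\delta/4$ of the $k$-sets $A$, this holds for a proportion at least $\delta/4$ of the possible sets $B$. As $\Omega$ is large, it then holds for two disjoint sets $B$, and taking commutators gives $\Alt(A) \leqslant D$. The maximal sets $\Omega_j$ with $|\Omega_j| \geq 3$ and $\Alt(\Omega_j) \leqslant D$ are pairwise disjoint. Therefore
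\[
\delta/4 \leq \sum_j (|\Omega_j|/|\Omega|)^k \leq \max_j\, (|\Omega_j|/|\Omega|)^{k-1},
\]
and the result follows.
\end{proof}

\begin{Lem} \label{L:factors}
For each $\varepsilon > 0$, there exists $b$ with the following property. Let $N \leqslant \Sym(\Delta)$ be a finite transitive group which is a direct product of nonabelian simple groups. If $g \in \Sym(\Delta)$ normalizes $N$ and fixes at least $\varepsilon|\Delta|$ points, then $g$ normalizes all but at most $b$ of the simple factors of $N$.
\end{Lem}

\begin{proof}
By Lemma \ref{L:width}(ii), it is enough to bound the number of factors in a subproduct $R$ such that $R' = gRg^{-1}$ satisfies $R \cap R' = 1$. For $y \in R$, write $y' = gyg^{-1}$. Choose an $R$-orbit in which $g$ fixes a proportion at least $\varepsilon$ of the points, and let $x$ be one of these points. Then $Y = \{\, y \in R \mid gyx = yx \,\}$ has density at least $\varepsilon$. The stabilizer $D$ of $x$ in $R \times R'$ contains $y^{-1}y'$ for all $y \in Y$.

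The projection of $D$ to $R'$ has index at most $1/\varepsilon$. So it contains $S' = gSg^{-1}$, where $S$ is the product of all but boundedly many of the factors of $R$. Thus $S'$ normalizes $D \cap R'$. No simple factor of $N$ fixes $x$, and so $D \cap R'$ projects trivially to $S'$. In other words, the $R$-coordinate of an element of $D$ determines its $S'$-coordinate.

For $y_1, y_2 \in Y$, we have that $(y_1^{-1}y_2)(y_1y_2^{-1})' \in D$. Hence for such pairs, $a = y_1^{-1}y_2$ determines the $S$-coordinate of $y_1y_2^{-1} = y_1a^{-1}y_1^{-1}$. But if $y_1, y_2 \in R$ are independent and uniform, then so are $a$ and $y_1$. Given $a$, each coordinate of $y_1a^{-1}y_1^{-1}$ in which $a$ is nontrivial takes a prescribed value with probability at most $1/2$, independently of the other coordinates. If $S$ has $k$ factors, we obtain that $\varepsilon^2 \leq (1/2 + 1/60)^k$, which bounds $k$.
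\end{proof}

\begin{Lem} \label{L:core}
Let $N \trianglelefteq Q$ be finite groups with $Q/N = \Alt(\Omega)$. For $A \subseteq \Omega$ with $|A| \geq 5$, let $Q_A$ be the preimage of $\Alt(A)$. Then there is a smallest normal subgroup $E_A$ of $Q_A$ which maps onto $\Alt(A)$. Furthermore:
\begin{enumerate}
\item[(i)] $E_A$ is perfect, and each of its proper normal subgroups is contained in $N$.
\item[(ii)] If $B \subseteq A$, then $E_B \leqslant E_A$. If some subgroups $\Alt(B_k)$ generate $\Alt(A)$, then the $E_{B_k}$ generate $E_A$.
\end{enumerate}
\end{Lem}

\begin{proof}
If two normal subgroups of a group map onto $\Alt(A)$, then so does their commutator, and hence so does their intersection. Thus $E_A$ exists and is perfect. If $E \trianglelefteq E_A$ is not contained in $N$, then $E$ maps onto $\Alt(A)$. The same is then true of the intersection of its $Q_A$-conjugates, and so $E = E_A$.

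For (ii), note that $E_A \cap Q_B$ is normal in $Q_B$ and maps onto $\Alt(B)$. The group generated by the $E_{B_k}$ is normalized by $N$ and maps onto $\Alt(A)$, so it is normal in $Q_A$ and contains $E_A$.
\end{proof}

\begin{Lem} \label{L:second}
Suppose that $|\Omega| = d \geq 20$, that $g \in \Sym(\Omega)$ moves $s$ points, and that $U$ is a uniformly random $r$-subset of $\Omega$, where $r \leq d/10$. Let $\lambda = rs/d$. Then $gU = U$ with probability at most $(1 + \lambda/4)^{-1}$.
\end{Lem}

\begin{proof}
We can suppose that $\lambda > 0$. Let $A$ be as in Lemma \ref{L:width}(ii), and let $Z$ be the number of $a \in A$ with $a \in U$ and $ga \notin U$. Each of these $|A|$ events has probability $p = r(d-r)/d(d-1)$, so $\E[Z] \geq \lambda/4$. Any two of them occur together with probability
\[
p^2\, \frac{r-1}{r}\, \frac{d-r-1}{d-r}\, \frac{d(d-1)}{(d-2)(d-3)} \leq p^2\, \frac{(d-10)(d-1)}{(d-2)(d-3)} \leq p^2 .
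\]
Hence $\E[Z^2] \leq \E[Z] + \E[Z]^2$. By the Cauchy-Schwarz inequality, $Z = 0$ with probability at most $(1 + \E[Z])^{-1}$.
\end{proof}

\section{Generic subgroups} \label{S:frame}

For each $n$, fix a chief series $G_n = N_0 > N_1 > \dots > N_t = 1$. A {\em component of level $i$\/} is a nonabelian simple direct factor $T$ of $N_i/N_{i+1}$. It is {\em alternating\/} if $T \cong \Alt(\Omega_T)$ with $|\Omega_T| \geq 20$. In this case, the normalizer of $T$ in $G_n$ acts naturally on $\Omega_T$. We take the sets $\Omega_T$ to be pairwise disjoint, and we say that $U \subset \Omega_T$ is {\em small\/} if $|U| \leq |\Omega_T|/10$.

For $H \leqslant G$, let
\[
D_T = T \cap \big( (H \cap G_n)N_{i+1}/N_{i+1} \big).
\]
If $T$ is alternating, let $U_T$ be the least small set $U$ such that $\Alt(\Omega_T \sm U) \leqslant D_T$; and let $U_T = \emptyset$ if there is no such set. Note that $U_T$ is preserved by the elements of $H \cap G_n$ which normalize $T$.

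We use the same notation for the corresponding internal objects in $L = \prod_\omega G_n$. An internal component $T$ is {\em active\/} if $G$ normalizes but does not centralize $T$. Since $G$ is simple, no nonidentity element of $G$ centralizes an active component. Let $U$ be the union of the sets $U_T$ over the active alternating components. Then $G$ acts on each of the corresponding sets $\Omega_T$, and we write $G_u$ for the stabilizer of a point $u$.

\begin{Def} \label{D:frame}
A {\em frame\/} for $H$ is a pair $(g, \omega)$, where $1 \neq g \in H$ and $\omega$ is a nonprincipal ultrafilter, such that the following hold.
\begin{enumerate}
\item[(F1)] For each internal $i$, a non-negligible proportion of the $y \in N_i$ satisfy $y^{-1}gy \in H^*$.
\item[(F2)] If $u \in U$, $h \in G$ and $hu \in U$, then $hu = u$.
\item[(F3)] Each $h \in G$ moves only finitely many points of $U$.
\item[(F4)] If $u, u' \in U$ are distinct and $G_u = G_{u'}$, then $G_u = G$.
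\end{enumerate}
\end{Def}

By (F2), the group $H$ fixes $U$ pointwise.

\begin{Prop} \label{P:frame}
If $\nu$ is an IRS with $\nu(\{1\}) = 0$, then $\nu$-a.e.\ $H$ has a frame. Given finitely many such random subgroups on a common probability space, they almost surely have frames with a common ultrafilter.
\end{Prop}

\begin{proof}
Fix $1 \neq g \in G$ and $\varepsilon > 0$. For all large $n$, we will define an event $B_n$ with $\nu(\{\, H \in B_n \mid g \in H \,\}) \leq 3\varepsilon$, such that $(g,\omega)$ is a frame for $H$ whenever $g \in H$ and $H \notin B_n$ for $\omega$-almost all $n$. By Fatou's Lemma, outside a set of measure $3\varepsilon$, every $H \ni g$ avoids infinitely many $B_n$ and so has a frame. This will prove the first statement. The second follows by taking unions of finitely many such events. We define $B_n$ in three steps.

\smallskip\noindent
{\em Step 1.} Let $Z_i$ be the proportion of $y \in N_i$ such that $y^{-1}gy \in H$. This is the conditional probability that $g \in H$ given the $\sigma$-algebra of $N_i$-invariant events, and these $\sigma$-algebras increase with $i$. By stopping at the first $i$ with $Z_i < \varepsilon$, we see that the probability that $g \in H$ and $\min_i Z_i < \varepsilon$ is at most $\varepsilon$. We include the event $\min_i Z_i < \varepsilon$ in $B_n$. This ensures (F1).

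\smallskip\noindent
{\em Step 2.} List the alternating components of $G_n$ which are normalized but not centralized by $g$ as $T_1, T_2, \dots$, in order of increasing level. Write $\Omega_k$, $U_k$ for $\Omega_{T_k}$, $U_{T_k}$. Let $d_k = |\Omega_k|$ and $r_k = |U_k|$, let $s_k$ be the number of points of $\Omega_k$ moved by $g$, and let $\lambda_k = r_ks_k/d_k$.

Let $F_k \leqslant G_n$ be the preimage of the product of the $T_j$ with $j \geq k$ which have the same level as $T_k$. Then $F_k \geqslant F_{k+1}$. The group $F_k$ induces $\Alt(\Omega_k)$ on $\Omega_k$ and acts trivially on $\Omega_j$ for $j < k$. Hence $r_k$ and $U_1, \dots, U_{k-1}$ are measurable with respect to the $F_k$-invariant events; and conditionally on these events, $U_k$ is a uniform $r_k$-subset of $\Omega_k$. By Lemma \ref{L:second},
\[
\E \Big[ \prod_k (1 + \lambda_k/4)\, 1_{[gU_k = U_k]} \Big] \leq 1 .
\]
If $g \in H$, then $gU_k = U_k$ for all $k$. So with $C = 4/\varepsilon$, the probability that $g \in H$ and $\sum_k \lambda_k > C$ is at most $\varepsilon$. We include the event $\sum_k \lambda_k > C$ in $B_n$.

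\smallskip\noindent
{\em Step 3.} Fix $1 \neq h \in G$ and $\eta > 0$. For some $a$ and all sufficiently large $m$, the element $h$ is a product of $a$ conjugates of $g^{\pm 1}$ by elements of $G_m$. Let $n \geq m$. Say that $k$ is {\em relevant\/} if $G_m$ normalizes $T_k$ and $\lambda_1 + \dots + \lambda_k \leq C$. Whether $k$ is relevant is an $F_k$-invariant event; and if it is, then $h$ moves at most $as_k$ points of $\Omega_k$. Let $V$ be the union of the $U_k$ with $k$ relevant. Then the number $Y$ of points of $V$ moved by $h$ satisfies
\begin{equation} \label{E:one}
\E[Y] \leq aC .
\end{equation}

Let $s(m)$ be the least value of $s_k$, over all $n \geq m$ and all $T_k$ normalized by $G_m$. Then $s(m) \to \infty$, since otherwise an ultraproduct of the sets $\Omega_k$ would contradict Lemma \ref{L:nonfin}(i). For relevant $k$, the conditional expectation of the number of $u \in U_k$ with $hu \in U_k \sm \{u\}$ is at most $as_k(r_k/d_k)^2 = a\lambda_k^2/s_k$. Therefore
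\begin{equation} \label{E:two}
\E\big[\, |\{\, u \in V \mid hu \in V \sm \{u\} \,\}| \,\big] \leq aC^2/s(m).
\end{equation}

Let $\kappa(m)$ be the least number of $G_m$-conjugates of $J$ which omit $h$, as $J$ ranges over the subgroups of $G_m$ with $g \in J$ and $h \notin J$. By Lemma \ref{L:nonfin}(ii) and the compactness of $\Sub_G$, we have that $\kappa(m) \to \infty$. In any finite $G_m$-set, the points whose stabilizer is a given such $J$ make up at most $1/\kappa(m)$ of the points moved by $h$. Let $Y'$ be the number of unordered pairs of distinct points of $V$ which have the same stabilizer $J$ in $G_m$, where $g \in J$ and $h \notin J$. Pairs within one relevant $U_k$ contribute at most $(a\lambda_k)^2/\kappa(m)$ to the conditional expectation. Pairs with one point in $U_k$ and the other in an earlier $U_j$ contribute at most $a\lambda_k/\kappa(m)$ for each earlier point moved by $h$. Using (\ref{E:one}), we obtain that
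\begin{equation} \label{E:three}
\E[Y'] \leq 2(aC)^2/\kappa(m).
\end{equation}

By (\ref{E:one})--(\ref{E:three}), we can choose $m = m(h)$ such that for every $n \geq m$, the following holds outside an event of probability $\eta$: we have $Y \leq 2aC/\eta$ and $Y' = 0$, and $h$ maps no point of $V$ to a different point of $V$. Enumerate $G \sm \{1\}$ as $h_1, h_2, \dots$ and apply this to $h_j$ with $\eta = 2^{-j}\varepsilon$. We include the exceptional event for $h_j$ in $B_n$ whenever $n \geq m(h_j)$.

\smallskip
Now suppose that $g \in H$ and that $H \notin B_n$ for $\omega$-almost all $n$. Then every active alternating component is relevant for each $h$, and so (F2) and (F3) hold. As $g$ fixes $U$ pointwise, (F4) follows from the condition that $Y' = 0$, applied to any $h \notin G_u$.
\end{proof}

\section{Maximal overgroups} \label{S:max}

Throughout this section, $H$ is a subgroup with a fixed frame $(g,\omega)$.

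Outer automorphism groups of finite simple groups are solvable, and an infinite simple group is not locally solvable. So if $G$ normalizes an internal component $T$, then $G$ acts on $T$ by inner automorphisms. We write $y \mapsto y_T$ for the resulting homomorphism $G \to T$. If $T$ is active, this map is injective and $T$ is infinite.

\begin{Lem} \label{L:cover}
Let $T$ be an active component. If $T$ is not alternating, then $D_T = T$. If $T$ is alternating, then every $1 \neq h \in G$ moves infinitely many points of $\Omega_T$, the set $U_T$ has negligible density, and $\Alt(\Omega_T \sm U_T) \leqslant D_T$.
\end{Lem}

\begin{proof}
Let $T$ have level $i$, and work modulo $N_{i+1}$. Averaging (F1) over the cosets of $T$ in $N_i$, we find an $N_i$-conjugate $\gamma$ of $g$ such that $y\gamma y^{-1} \in H^*$ for a non-negligible proportion of the $y \in T$. The element $\gamma$ acts on $T$ as conjugation by some $x \in (g_T)^T$. For any two such elements $y_1$, $y_2$,
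\[
(y_1 x y_1^{-1})^{-1}(y_2 x y_2^{-1}) = (y_1 \gamma y_1^{-1})^{-1}(y_2 \gamma y_2^{-1}) \in D_T .
\]
So a left coset of $D_T$ contains a non-negligible proportion of $(g_T)^T$. If $T$ is alternating, the result follows from Lemmas \ref{L:nonfin}(i) and \ref{L:alt}.

Otherwise $T$ is of Lie type. Suppose that $D_T \neq T$. Then $[T:D_T]$ is infinite. By Lemma \ref{L:coset} and Theorem \ref{T:char}, the field is finite, $T$ is classical of infinite dimension, and $g_T$ has finite support. The corresponding eigenvalue lies in the field of the natural module, so $g_T$ has a finitary lift to the general linear group of this module. By simplicity, every $y_T$ has such a lift. These lifts are unique, so they define a faithful finitary representation of $G$, which is a contradiction.
\end{proof}

Let $T$ be an active alternating component of level $i$. We apply Lemma \ref{L:core} with $N = N_{i+1}$ and $Q$ the preimage of $T$. This gives internal subgroups $E_A \leqslant N_i$ for internal sets $A \subseteq \Omega_T$. They are normalized by $N_{i+1}$, and $yE_Ay^{-1} = E_{yA}$ for all $y \in L$ which normalize $T$. We call $E_{\Omega_T \sm U_T}$ the {\em core\/} of $T$.

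For the next lemma, suppose that $K$ is an internal subgroup and $j$ is an internal index such that
\begin{equation} \label{E:K}
g \in K \quad \text{and} \quad H^* \cap N_j \leqslant K .
\end{equation}
Let $\Delta = KN_j/KN_{j+1}$ with base point $c$, and let $\bar{N}$ be the transitive group induced on $\Delta$ by $N_j$. If $y \in N_j$ and $y^{-1}gy \in H^*$, then $g^{-1}y^{-1}gy \in H^* \cap N_j$ and so $g$ fixes $yc$. By (F1), $g$ fixes a non-negligible proportion of $\Delta$.

\begin{Lem} \label{L:step}
With the above notation, let $R$ be either $G$ or the core of an active alternating component. Suppose that $R \leqslant KN_j$ and $R \nleqslant KN_{j+1}$. Then $\bar{N}$ is a direct product of components of level $j$. Each of these is normalized by $R$, which acts on it by inner automorphisms.
\end{Lem}

\begin{proof}
We first claim that $R$ acts trivially in any internal action of $KN_j$, on a set or on a vector space over a finite field, in which $g$ acts finitarily. For $R = G$, this is Lemma \ref{L:nonfin}(i).

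Suppose that $R$ is the core of a component $T$ of level $i$. Then $g$ normalizes $R$ and moves infinitely many points of $\Omega_T \sm U_T$. By Lemma \ref{L:width}(ii), there exists $e \in R$ such that $[g,e] \in R$ has infinite order modulo $N_{i+1}$. By Lemma \ref{L:width}(i), some positive power of $[g,e]$ acts trivially. So the kernel of the action meets $R$ in an internal normal subgroup which is not contained in $N_{i+1}$. The claim now follows from Lemma \ref{L:core}(i).

Suppose that $\bar{N}$ is abelian. Then $\Delta$ is an internal affine space over a prime field, on which $KN_j$ acts by affine maps. The fixed points of $g$ form an affine subspace of finite index. So either $g$ acts trivially on $\Delta$, or else the field is finite and $g$ acts finitarily in the linear representation associated with the affine action. In both cases, the claim implies that $R$ fixes $c$, which is a contradiction.

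Thus $\bar{N}$ is a direct product of components of level $j$. By Lemma \ref{L:factors}, $g$ acts finitarily on the set of these components, and so $R$ normalizes each of them. We have already noted that $G$ induces inner automorphisms. A core does so because it is an internal perfect group.
\end{proof}

\begin{Lem} \label{L:contain}
The core of every active alternating component is contained in $H^*$.
\end{Lem}

\begin{proof}
Let $E$ be the core of a component $T$ of level $i$. By Lemma \ref{L:cover}, $E \leqslant H^*N_{i+1}$. If $E \nleqslant H^*$, then there exists $j \geq i+1$ such that $E \leqslant H^*N_j$ and $E \nleqslant H^*N_{j+1}$. We apply Lemma \ref{L:step} with $K = H^*$ and $R = E$.

Suppose that $E$ acts nontrivially on a simple factor $T'$ of $\bar{N}$. Since $N_j$ normalizes $E$, the image of $E$ in $\operatorname{Inn}(T')$ is normal, and so it is the whole group. It follows that $[E,N_j] \leqslant E \cap N_{i+1}$ also maps onto $\operatorname{Inn}(T')$. The kernel of $E \to \operatorname{Inn}(T')$ is contained in $N_{i+1}$ by Lemma \ref{L:core}(i). Hence $E \leqslant N_{i+1}$, which is absurd.

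So the image $\bar{E} \neq 1$ of $E$ in $\Sym(\Delta)$ centralizes the transitive group $\bar{N}$, and therefore acts semiregularly. In each $\bar{E}$-orbit, $g$ fixes either $0$ or $|C_{\bar{E}}(g)|$ points. By Lemma \ref{L:core}(i), $\bar{E}$ maps $g$-equivariantly onto $\Alt(\Omega_T \sm U_T)$, in which the centralizer of $g$ has infinite index. Thus $g$ fixes a negligible proportion of $\Delta$, which is a contradiction.
\end{proof}

Let $T$ be an active alternating component, and let $K$ be an internal subgroup which contains $E_{\Omega_T \sm W}$ for some small set $W$. By Lemma \ref{L:core}(ii), there is a least such set, which we denote by $W_T(K)$. It is preserved by the elements of $K$ which normalize $T$.

If $T$ has level $j$ and $H^* \cap N_j \leqslant K$, then Lemma \ref{L:contain} shows that $W_T(K)$ is defined. Together with (F2), it gives
\begin{equation} \label{E:support}
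W_T(K) \subseteq U_T, \quad \text{and} \quad K \cap G \text{ fixes } W_T(K) \text{ pointwise.}
\end{equation}

\begin{Lem} \label{L:jump}
Suppose that $K$ and $j$ satisfy (\ref{E:K}), that $G \leqslant KN_j$, and that $G \nleqslant KN_{j+1}$. Then the active factors of $\bar{N}$ are alternating, and each $y \in G$ acts on $\Delta$ as the product of the elements $y_T$ over these factors. Furthermore, for some such $T$, the set $W_T(K)$ contains a point which is not fixed by $G$.
\end{Lem}

\begin{proof}
By Lemma \ref{L:step}, $G$ normalizes every factor $T$ of $\bar{N}$. So the active factors are those with $g_T \neq 1$, and $y_T = 1$ for all $y \in G$ in the other factors. The group $D_T$ fixes $c$ and $T$ does not, so the active factors are alternating by Lemma \ref{L:cover}. For an active factor, $y_T$ fixes $c$ whenever $y$ fixes $W_T(K)$ pointwise.

Let $\bar{y} = \prod_T y_T \in \bar{N}$. Then $y \mapsto \bar{y}^{-1}y$ is a homomorphism from $G$ to the centralizer of $\bar{N}$ in $\Sym(\Delta)$, and this centralizer is semiregular. By (\ref{E:support}), both $g$ and $\bar{g}$ fix $c$. So $g$ lies in the kernel, and the homomorphism is trivial. The last statement follows because $G$ does not fix $c$.
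\end{proof}

\begin{Prop} \label{P:max}
Let $M \in \Max(H)$.
\begin{enumerate}
\item[(i)] There is a unique $u \in U$ such that $M = G_u$. In particular, $\Max(H)$ is locally finite.
\item[(ii)] The intersection $J$ of the other members of $\Max(H)$ acts highly transitively on $G/M$.
\end{enumerate}
\end{Prop}

\begin{proof}
(i) Fix $h \in G \sm M$. A subgroup of $L$ which contains $M$ meets $G$ in either $M$ or $G$, according to whether it omits or contains $h$. Let $i$ be the last internal index with $h \in M^*N_i$. Then Lemma \ref{L:jump} applies to $M^*$ and $i$. We obtain an active component $T$ of level $i$ and a point $u \in W_T(M^*)$ which is not fixed by $G$. By (\ref{E:support}) and maximality, $M = G_u$. Uniqueness follows from (F4), and local finiteness from (F3).

(ii) By (\ref{E:support}) and (F4), every point other than $u$ in any of the sets $W_{T'}(M^*)$ is fixed by $G$. Let
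\[
W = W_T(M^*), \qquad \Omega' = (\Omega_T \sm W) \cup \{u\}, \qquad E = E_{\Omega'} .
\]
Then $G$ preserves $\Omega'$ and normalizes $E$. Let $x_0$ be the base point of $L/M^*$, and let $O = Ex_0$. We identify $G/M$ with $Gx_0$.

\smallskip\noindent
{\em Claim 1.} $Gx_0 \subseteq O$.

\smallskip
Let $K = E\,N_{M^*}(E)$. This is an internal subgroup which contains $M$ and $M^* \cap N_{i+1}$. It is enough to show that $G \leqslant K$.

Let $y \in G$, and consider its action on $M^*N_i/M^*N_{i+1}$, as described in Lemma \ref{L:jump}. The elements $y_{T'}$ with $T' \neq T$ fix the base point, and $y_T \in \Alt(\Omega')$. Hence $y \in EM^*N_{i+1}$. Since $y$, $E$ and $N_{i+1}$ all normalize $E$, it follows that $y \in KN_{i+1}$.

Suppose that $G \nleqslant K$, and let $j \geq i+1$ be the last index with $h \in KN_j$. Then Lemma \ref{L:jump} applies to $K$ and $j$. It yields a point $u' \in U$, in a component of level $j$, which is fixed by $M$ but not by $G$. Thus $u' \neq u$ and $G_{u'} = M = G_u$, contradicting (F4). This proves Claim 1.

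\smallskip
An element of $E$ or of $G$ which fixes $x_0$ preserves $W$, and so fixes $u$. Thus we can define $\pi : O \to \Omega'$ by $\pi(ex_0) = eu$ for $e \in E$. The stabilizer of $x \in O$ has support $(W \sm \{u\}) \cup \{\pi(x)\}$ in $\Omega_T$. Consequently, $\pi(yx_0) = yu$ for $y \in G$; and $E_A$ fixes $x$ whenever $A \subseteq \Omega' \sm \{\pi(x)\}$.

\smallskip\noindent
{\em Claim 2.} If $S \subset \Omega'$ is an internal set of negligible density, then $E_{\Omega' \sm S}$ is transitive on $\pi^{-1}(\Omega' \sm S)$.

\smallskip
Let $x, x' \in \pi^{-1}(\Omega' \sm S)$. First suppose that $x' \in E_Ax$, where $A \subset \Omega'$ and $|A| \leq 15$. Choose $f \in E_{\Omega' \sm \{\pi(x), \pi(x')\}}$ such that $fA \cap S = \emptyset$. Then $f$ fixes both $x$ and $x'$, and so $x' \in fE_Af^{-1}x \subseteq E_{\Omega' \sm S}\,x$.

In general, Lemma \ref{L:core}(ii) gives an internal sequence $x = z_0, \dots, z_\ell = x'$ with $z_{k+1} \in E_{B_k}z_k$ for some $5$-sets $B_k \subset \Omega'$. For each $k$, choose a $5$-set $B_k' \subset \Omega'$ and a point $z_k' \in E_{B_k'}z_k$ with $\pi(z_k') \notin S$, taking $z_0' = x$ and $z_\ell' = x'$. The first case applies to each pair $z_k'$, $z_{k+1}'$, with $A = B_k' \cup B_k \cup B_{k+1}'$. This proves Claim 2.

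\smallskip
Next we show that
\begin{equation} \label{E:J}
E_{\Omega_T \sm (U_T \sm \{u\})} \leqslant J^* .
\end{equation}
By (i), $J$ is the intersection of finitely many groups $J_k \geqslant H$, none of which is contained in $M$. Namely, we take the intersection of all the members of $\Max(H)$ which contain $h$, together with the finitely many members other than $M$ which omit $h$. Since $J_k$ does not fix $u$, (\ref{E:support}) gives $W_T(J_k^*) \subseteq U_T \sm \{u\}$. Now (\ref{E:J}) follows.

Finally, let $y_1M, \dots, y_rM$ be distinct cosets in $G/M$, where $r \geq 2$. The points $y_ku$ are distinct, and by (F2) none of them lies in $U_T \sm W$. Apply Claims 1 and 2 with
\[
S = (U_T \sm W) \cup \{\, y_3u, \dots, y_ru \,\}.
\]
We obtain $e \in E_{\Omega' \sm S}$ which maps $y_1x_0$ to $y_2x_0$ and fixes $y_3x_0, \dots, y_rx_0$. By (\ref{E:J}), $e \in J^*$. For $\omega$-almost all $n$, the $n$th coordinate of $e$ is therefore an element of $J$ which maps $y_1M$ to $y_2M$ and fixes $y_3M, \dots, y_rM$. So in $J$, the pointwise stabilizer of any finite subset of $G/M$ is transitive on its complement.
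\end{proof}

\section{The proof of Theorem \ref{T:main}} \label{S:proof}

Part (i) follows from Propositions \ref{P:frame} and \ref{P:max}. By the Lusin-Novikov Theorem, $P = \Max(H)$ is a measurable function of $H$, and so it is an invariant random locally finite subset of $X$. Note that distinct members of $P$ are not conjugate, since the intersection of the members other than $M$ fixes no point of $G/M$.

\begin{proof}[Proof of (ii)]
Suppose that $\nu \neq \delta_1$ is ergodic, and let $\Lambda(B) = \E[\,|P \cap B|\,]$ be the intensity of $P$. Since $P_\Lambda$ has intensity $\Lambda$, this is the only possible choice.

Discarding an invariant null set, we can suppose that $P$ always has the properties in (i). Write $P \sim_n P'$ if $P'$ is obtained by conjugating each member of $P$ by its own element of $G_n$. Only finitely many members are affected, so the classes of $\sim_n$ are finite. By (i), if $M \in P$ and $y \in G$, then some element of $G$ lies in all the other members of $P$ and conjugates $M$ to $yMy^{-1}$. Changing one member at a time, we see that $\sim_n$ is contained in the orbit equivalence relation of $G$. Hence it preserves the distribution of $P$.

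It follows that, given the $\sim_n$-class of $P$, its members are independent and uniform in their $G_n$-conjugacy classes. The relations $\sim_n$ increase and their union is the orbit equivalence relation. So by ergodicity and the reverse martingale theorem, conditional expectations given the $\sim_n$-class converge almost surely to unconditional expectations.

Let $X_m = \bigcup_{h \in G_m} X_h$, and let $f : X \to [0,1]$ be a Borel function which vanishes outside $X_m$. Let $A_nf$ be the average of $f$ under conjugation by $G_n$. Then almost surely
\begin{equation} \label{E:gen}
\E\Big[ \prod_{M \in P} (1 - f(M)) \Big] = \lim_{n \to \infty} \prod_{M \in P} (1 - A_nf(M)).
\end{equation}
Take $f = \frac12 1_{X_m}$. The left side is positive, so the sums $\sum_{M \in P} A_nf(M)$ are almost surely bounded. These sums are conditional expectations of $\frac12|P \cap X_m|$, and by truncation we conclude that $\Lambda(X_m) < \infty$. If $Z \subseteq X$ is an invariant set of finite measure, then $|P \cap Z|$ is constant by ergodicity, and so $\Lambda(Z)$ is an integer. Thus $\Lambda$ is admissible.

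Write $X = Z_\infty \sqcup \bigsqcup_i Z_i$, where $\Lambda$ is ergodic on each $Z_i$ with finite positive measure $k_i$, and $\mu = \Lambda|_{Z_\infty}$ has no invariant sets of finite positive measure. Let $\rho_i = k_i^{-1}\Lambda|_{Z_i}$. We evaluate the limit in (\ref{E:gen}) on each piece.
\begin{itemize}
\item The set $P$ has exactly $k_i$ points in $Z_i$, and $A_nf(M) \to \int f\, d\rho_i$ for each of them.
\item The sum of $A_nf(M)$ over $P \cap \bigcup_{i > I} Z_i$ has expectation $\sum_{i>I} k_i \int f\, d\rho_i$. This is independent of $n$ and tends to $0$ as $I \to \infty$.
\item The sum of $A_nf(M)$ over $P \cap Z_\infty$ converges almost surely to $\int f\, d\mu$. The sum of the squares has expectation $\|A_nf\|^2_{L^2(\mu)}$, which tends to $0$ because $L^2(\mu)$ has no nonzero invariant vectors. So the product over $P \cap Z_\infty$ converges in probability to $\exp(-\int f\, d\mu)$.
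\end{itemize}
Therefore
\[
\E\Big[ \prod_{M \in P} (1 - f(M)) \Big] = \exp\Big(-\int f\, d\mu\Big) \prod_i \Big(1 - \int f\, d\rho_i\Big)^{k_i}.
\]
This is the generating functional of $P_\Lambda$, and the generating functional determines the distribution of a point process (see, for example, \cite{lp}).
\end{proof}

\begin{proof}[Proof of (iii)]
Let $\Lambda = \mu + \sum_i \mu_i$ be admissible. By Lemma \ref{L:nonfin}(ii), $\Lambda$ has no atoms, so the points of $P_\Lambda$ are almost surely distinct.

By the Jordan-Schur Theorem, $G$ has no nontrivial finite dimensional unitary representations. So if a unitary representation of $G$ has no nonzero invariant vectors, then neither does its tensor product with any other unitary representation. This applies to $L^2(\mu)$ and to the spaces $L^2_0(\mu_i)$. The $L^2$-space of the Poisson process is the symmetric Fock space over $L^2(\mu)$ (see \cite{lp}). It follows that $P_\Lambda$ and $\nu_\Lambda$ are ergodic.

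Next we check that $H = \bigcap P_\Lambda$ is nontrivial. Fix $g \neq 1$, and choose $r$ such that $\sum_{i > r} \mu_i(X_g) < 1$. Write $H = H_0 \cap M_1 \cap \dots \cap M_r$, where $M_i$ is the point with distribution $\mu_i$ and $H_0$ is the intersection of the remaining points. Then $g \in H_0$ with positive probability, so $H_0 \neq 1$ almost surely by ergodicity.

If $r \geq 1$, take frames for $H_0, M_1, \dots, M_r$ with a common ultrafilter. Proposition \ref{P:max}(i), applied to $M_1$, shows that there is an active alternating component $T$. By Lemmas \ref{L:cover} and \ref{L:contain}, all of $H_0^*, M_1^*, \dots, M_r^*$ contain $E_{\Omega_T \sm S}$ for a single set $S$ of negligible density. Hence $H \neq 1$.

Clearly $P_\Lambda \subseteq \Max(H)$. If $M \in \Max(H) \sm P_\Lambda$, then the intersection of the other members of $\Max(H)$ is contained in $H \leqslant M$, which contradicts (i). Thus $\Max(H) = P_\Lambda$, and $\nu_\Lambda$ determines $\Lambda$. Conversely, if an ergodic IRS $\nu \neq \delta_1$ concentrates on intersections of maximal subgroups, then $H = \bigcap \Max(H)$ almost surely, and so $\nu = \nu_\Lambda$ by (ii).
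\end{proof}

\section{The proof of Theorem \ref{T:semi}} \label{S:semi}

Now suppose that each $G_n$ is a direct product of nonabelian simple groups. We identify the components with the simple direct factors. Each component is then normal in $L$, and $E_A = \Alt(A)$.

Let $H$ be a subgroup with a frame. If $T$ is an active component which is not alternating, then $T \leqslant H^*$. This follows from the proof of Lemma \ref{L:cover}, on averaging over the cosets of $T$ in $N_0 = L$ and not passing to a quotient. The elements of $G$ project trivially to the components which are not active. For an internal subgroup $K \geqslant H^*$, let $W(K) \subseteq U$ be the union of the sets $W_T(K)$. Using (\ref{E:support}), we obtain that
\begin{equation} \label{E:fix}
K \cap G = \bigcap_{u \in W(K)} G_u .
\end{equation}
It remains to prove that the proper subgroups among the $G_u$ are maximal.

For $1 \neq h \in G_\ell$ and $\eta > 0$, say that $J \leqslant G_\ell$ is {\em $(h,\eta)$-large\/} if in every finite $G_\ell$-set, $J$ fixes a proportion at most $\eta$ of the points moved by $h$. This property passes to the overgroups of $J$ in $G_\ell$ and in $G_{\ell+1}$.

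\begin{Lem} \label{L:large}
If $H$ has a frame, then for all $h \neq 1$ and $\eta > 0$, the group $H \cap G_\ell$ is $(h,\eta)$-large for all sufficiently large $\ell$.
\end{Lem}

\begin{proof}
By \L o\'s's Theorem, it is enough to show that in any internal $L$-set $\Delta$, the group $H^*$ fixes a negligible proportion of the points moved by $h$. Let $L_x$ be the stabilizer of $x \in \Delta$. If $x$ is fixed by $H^*$ and moved by $h$, then by (\ref{E:fix}), $W(L_x)$ contains one of the finitely many points of $U$ which are moved by $h$. Fix such a point $u \in U_T$, and let $\Delta_u$ be the set of $x$ fixed by $H^*$ with $u \in W_T(L_x)$.

By Lemma \ref{L:cover} and (F3), there are infinitely many $w \in \Omega_T \sm U_T$ such that $hw \notin U_T \cup \{w\}$. For each of these, choose $\tau_w \in T$ which maps $u$ to $w$ and fixes $U_T \sm \{u\}$ pointwise. If $x \in \tau_w\Delta_u$, then $W_T(L_x) \sm U_T = \{w\}$. Hence the sets $\tau_w\Delta_u$ are pairwise disjoint. Also $h$ does not preserve $W_T(L_x)$ for such $x$, so these sets consist of points moved by $h$. It follows that $\Delta_u$ is a negligible proportion of the points moved by $h$.
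\end{proof}

\begin{Lem} \label{L:nested}
If $\nu(\{1\}) = 0$, then $\nu$-a.e.\ $H$ has a frame such that $G_u \nleqslant G_{u'}$ whenever $u, u' \in U$ are distinct and $G_{u'} \neq G$.
\end{Lem}

\begin{proof}
We return to the proof of Proposition \ref{P:frame}. In the present setting, given the $G_n$-conjugacy class of $H \cap G_n$, the sets $U_k$ are independent uniform $r_k$-subsets.

Fix $h \neq 1$ and $\eta > 0$. By Lemma \ref{L:large}, we can choose $\ell$ such that $H \cap G_\ell$ is $(h,\eta)$-large with probability at least $1 - \eta$. For large $n$, consider the ordered pairs of distinct points $u, u' \in \bigcup_k U_k$ which are both moved by $h$, and such that $(G_\ell)_u$ is $(h,\eta)$-large and fixes $u'$. On the event that $\sum_k \lambda_k \leq C$, the conditional expectation of the number of such pairs is at most
\[
\sum_{k,k'} \frac{r_k}{d_k}\,\frac{r_{k'}}{d_{k'}} \cdot as_k \cdot \eta\, as_{k'} \leq \eta (aC)^2 .
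\]
For $h = h_j$, take $\eta$ so small that $\eta + \eta(aC)^2 \leq 2^{-j}\varepsilon$. For large $n$, we add to $B_n$ the events that $H \cap G_\ell$ is not $(h,\eta)$-large and that such a pair exists. This increases the bound $3\varepsilon$ to $4\varepsilon$.

Suppose that in the resulting frame, $G_u \leqslant G_{u'} \neq G$ with $u \neq u'$, and choose $h \notin G_{u'}$. Since $H \leqslant G_u$, the points $u$, $u'$ form one of the excluded pairs, which is a contradiction.
\end{proof}

Let $\nu \neq \delta_1$ be an ergodic IRS, and let $H$ have a frame as in Lemma \ref{L:nested}. Suppose that $u \in U$ and $G_u \leqslant K < G$. By (\ref{E:fix}), there exists $u' \in W(K^*)$ with $K \leqslant G_{u'} \neq G$. Then $u' = u$, and so $K = G_u$. Thus each $G_u$ is either $G$ or a maximal subgroup. Applying (\ref{E:fix}) to $H^*$, we see that $H$ is an intersection of maximal subgroups. By Theorem \ref{T:main}(iii), the ergodic IRS's are as listed in Theorem \ref{T:semi}.

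Finally, every admissible $\Lambda$ is the intensity of $\Max(H)$ for $\nu_\Lambda$. By Proposition \ref{P:max}(i), each member of $\Max(H)$ has the form $G_u$. Writing $u = (u_n)$, this is the limit along $\omega$ of the groups $(G_n)_{u_n}$. This completes the proof of Theorem \ref{T:semi}.

\section{The proof of Theorem \ref{T:wild}} \label{S:wild}

Let $K = \bigcup_{n \geq 1} K_n$ be an increasing union of finite groups. We define finite sets $Y_n$ and wreath products $G_n = K_n^{Y_n} \rtimes \Alt(Y_n)$ inductively, starting with $|Y_1| = 5$. An element $g \in G_n$ consists of a permutation of $Y_n$ and a label $c(g,y) \in K_n$ for each $y \in Y_n$. Let
\[
Y_{n+1} = (Y_n \times \{1, \dots, k_n\}) \sqcup R_n,
\]
where $R_n$ consists of two regular $G_n$-orbits, and $k_n \geq 2$ is a multiple of $|K_n|$ so large that $|R_n| \leq 2^{-n}|Y_{n+1}|$. We embed $G_n$ in $G_{n+1}$ by repeating the permutation and labels of $g$ on each copy of $Y_n$, and by using trivial labels on $R_n$. Let $G = \bigcup G_n$.

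Each label is repeated $k_n$ times, so $G_n$ lies in the derived subgroup of $G_{n+1}$. Every $1 \neq g \in G_n$ acts nontrivially on $Y_{n+1}$, so its normal closure in the wreath product $G_{n+1}$ contains this derived subgroup. Thus $G$ is simple. The number of points of $Y_m$ moved by $g$ tends to infinity with $m$, so Lemma \ref{L:width} shows that $G$ is not finitary.

Let $Y$ be the space of maximal sequences $y = (y_n)_{n \geq n_0}$ such that $y_n \in Y_n$ and $y_{n+1} \in \{y_n\} \times \{1, \dots, k_n\}$. Give each cylinder set of level $n$ the mass $(k_1 \cdots k_{n-1})^{-1}$. By the choice of $k_n$, the total mass is finite, and we normalize it to obtain a probability measure $m$. Then $G$ acts ergodically on $(Y,m)$ and highly transitively on each orbit. The labels define a cocycle $c : G \times Y \to K$.

Let $\kappa$ be an ergodic IRS of $K$, and let $\nu^\kappa$ be the distribution of
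\[
H(y,J) = \{\, g \in G_y \mid c(g,y) \in J \,\}, \qquad (y,J) \sim m \times \kappa .
\]
This map is equivariant for the measure preserving action
\[
g \cdot (y,J) = (\,gy,\; c(g,y)\,J\,c(g,y)^{-1}\,),
\]
so $\nu^\kappa$ is an IRS of $G$. For $k \in K_n$, let $g_{k,n} \in G_n$ be the element with trivial permutation and constant label $k$. On the set of $y$ for which $y_n$ is defined, whose measure tends to $1$, this element acts by $(y,J) \mapsto (y, kJk^{-1})$; and it lies in $H(y,J)$ if and only if $k \in J$. The first fact shows that the action on $Y \times \Sub_K$ is ergodic. The second shows that $\nu^\kappa$ determines $\kappa$.

Finally, $H = H(y,J)$ lies between the maximal subgroup $G_y$ and its nontrivial normal subgroup $H(y,1)$. In particular, $\nu^\kappa$ is nontrivial. Suppose that $\Max(H)$ has a member $M \neq G_y$. By Theorem \ref{T:main}(i), $G_y$ is transitive on $G/M$. Its normal subgroup $H(y,1)$ fixes a point of $G/M$ and therefore acts trivially, which contradicts the simplicity of $G$. Hence $\Max(H) = \{G_y\}$ almost surely, and the distribution of this set does not depend on $\kappa$. This completes the proof of Theorem \ref{T:wild}.

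\end{document}
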